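# The Gersten conjecture for p-adic Tate twists on smooth and semistable schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sakagaito proved that, on a local ring of a smooth scheme over a mixed characteristic discrete valuation ring, the Gersten complex of $H^{n+1}_{\text{ét}}(-,\mathbb Z/p^r(n))$ is exact at its first two terms. For odd $p$ we prove exactness at every term and in every degree. For $p=2$ we show that this is false in general, and we locate the defect. We also prove the full Gersten conjecture, for all $p$, on henselian local rings of strictly semistable schemes of any dimension. For these ramified regular local rings we obtain Gersten's conjecture for $K$-theory with $\mathbb Z/p^r$-coefficients as well.

## 1. Introduction

Let $V$ be any discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, fraction field $K$ and residue field $k$. A $V$-scheme $X$ of finite type is *strictly semistable* if it is Zariski locally étale over some
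$$B_{m,d}=\operatorname{Spec}V[t_0,\dots,t_d]/(t_0\cdots t_m-\pi),\qquad 0\le m\le d.$$
The case $m=0$ is the smooth case. Write $j\colon X_K\to X$ and $\iota\colon X_k\to X$ for the inclusions.

For $n\ge0$ and $r\ge1$, the $p$-adic étale Tate twist $\mathfrak T=\mathfrak T_r(n)$ is defined by a triangle
$$\mathfrak T\to\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}\to\iota_*\nu[-n].\tag{1}$$
Here $\nu=\nu^{n-1}_{X_k,r}$ is Sato's logarithmic Hodge–Witt sheaf, which is zero for $n=0$. The second arrow comes from the tame symbol, which is a surjection $R^nj_*\mu_{p^r}^{\otimes n}\to\iota_*\nu$ [Sa2, Sa3]. For smooth $X$, the complex $\mathfrak T$ is the étale motivic complex $\mathbb Z/p^r(n)$ [Ge, Theorem 1.3].

Let $R$ be a local ring of $X$, or its henselization. The Gersten conjecture asks whether the complexes
$$0\to H^q(R,\mathfrak T)\to H^q(\operatorname{Frac}R,\mu_{p^r}^{\otimes n})\to\bigoplus_{\operatorname{ht}\mathfrak p=1}H^{q+1}_{\mathfrak p}(R_{\mathfrak p},\mathfrak T)\to\bigoplus_{\operatorname{ht}\mathfrak p=2}H^{q+2}_{\mathfrak p}(R_{\mathfrak p},\mathfrak T)\to\cdots\tag{$G_q$}$$
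are exact.

### Previous results

* **Smooth, not henselian.** The degrees $q\le n$ are covered by Geisser's Gersten resolution for motivic cohomology with finite coefficients [Ge]. Sakagaito's main theorem [S1, Theorem 1.1] is, by [S1, Proposition 2.5], the exactness of $(G_{n+1})$ at its first two terms.
* **Smooth and henselian.** After Sakagaito's work with mod $p$ coefficients [S2], Lüders proved that all $(G_q)$ are exact when $V$ is henselian and $k$ is perfect [L1].
* **Semistable and henselian.** Sakagaito proved exactness when $\dim R=2$, $r=1$ and $\mu_p\subset V$. In any dimension he proved a variant with supports in the special fibre, assuming $\mu_{p^r}\subset V$ [S3]. Coefficients prime to $p$ are treated in [L2].
* **General ramified rings.** Feld showed that Gersten injectivity for $K$-theory with $p$-primary finite coefficients fails for a complete ramified regular local ring [Fe]. An integral counterexample is announced in [OA].

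### New results

**Theorem A.** *Let $X$ be strictly semistable over $V$, let $x\in X$, and let $R=\mathcal O^h_{X,x}$. Then $(G_q)$ is exact for all $q$, $n$ and $r$.*

There is no restriction on the dimension, the residue field or the roots of unity in $V$.

**Theorem B.** *Let $X$ be smooth over $V$, let $x\in X$, and let $R=\mathcal O_{X,x}$.*

1. *If $K(\mu_{p^r})/K$ is cyclic, then $(G_q)$ is exact for all $q$ and $n$. This applies if $p$ is odd, if $r\le2$, or if $\sqrt{-1}\in K$.*
2. *In general, $(G_q)$ is exact except possibly at the first term for $q\ge n+2$ and at the height one term for $q\ge n+1$. The cohomology of $(G_q)$ at the height one term is isomorphic to that of $(G_{q+1})$ at the first term, and is killed by $2$.*
3. *For $R=V=\mathbb Z_{(2)}[\sqrt3]$, the map $H^2(R,\mathbb Z/8)\to H^2(K,\mathbb Z/8)$ is not injective. Thus both exceptions in (2) occur.*

Theorem B contains the main theorem of [S1] for every $p$. The main new ingredient in Theorem A is the following statement about Rost's cycle modules.

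**Theorem C.** *Let $R$ be as in Theorem A. For every cycle module $M$ over $K$ and every $c>0$, we have $A^c(R[1/\pi],M)=0$.*

**Corollary D.** *Let $R$ be as in Theorem A. For all $q$ and $r$, the following Gersten complex is exact:*
$$0\to K_q(R;\mathbb Z/p^r)\to K_q(\operatorname{Frac}R;\mathbb Z/p^r)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}K_{q-1}(k(\mathfrak p);\mathbb Z/p^r)\to\cdots.$$

By [Fe], Corollary D does not extend to all henselian regular local rings. We make no claim about non-henselian local rings at non-smooth points.

Section 2 treats the generic fibre and Section 3 the special fibre. Sections 4 and 5 combine the two.

**Notation.** For an étale complex $E$ on a scheme $Z$, let $\operatorname{Cous}^q(Z,E)$ be row $q$ of the coniveau spectral sequence. Its term of degree $c$ is $\bigoplus_{z\in Z^{(c)}}H_z^{q+c}(E)$. We say that $E$ *satisfies Gersten on $Z$* if $0\to H^q(Z,E)\to\operatorname{Cous}^q(Z,E)$ is exact for all $q\in\mathbb Z$.

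We use throughout that $\operatorname{cd}_p\le1$ for affine noetherian $\mathbb F_p$-schemes, and for proper curves over separably closed fields of characteristic $p$ (SGA 4, X.5).

## 2. The generic fibre

A cycle module $M$ gives complexes with terms $\bigoplus_{z\in Z^{(c)}}M(k(z))$ and cohomology groups $A^c(Z,M)$. We use the following facts from [Ro, §§4–6, 8].

* There are flat pull-backs and finite push-forwards, and they satisfy base change.
* There are localization sequences, and $A^c$ is homotopy invariant. In particular $A^c(\mathbb G_m^a\times\mathbb A^b,M)=0$ for $c>0$.
* $A^c$ vanishes for $c>0$ on semilocal rings of smooth schemes over the base field.

These notions extend to henselizations by taking colimits along étale maps.

### 2.1. Smooth local rings

The following is the argument of Gillet and Levine [GiL], written for cycle modules.

**Lemma 2.1.** *Let $R$ be as in Theorem B. Then $A^c(R[1/\pi],M)=0$ for every cycle module $M$ over $K$ and every $c>0$.*

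*Proof.* We may assume that $x\in X_k$, that $X$ is affine and étale over $\mathbb A^d_V$ with $d\ge1$, and that the given class is represented by a cycle $\alpha$ on $X_K$. Let $Z\subset X$ be the closure of its support.

Then $\dim Z_k<d$, so $Z_k$ maps into a hypersurface of $\mathbb A^d_k$. After a change of coordinates $t_i\mapsto t_i+t_d^{e_i}$ for $i<d$, this hypersurface is finite over $\mathbb A_k^{d-1}$. Shrinking $X$, we may therefore assume that $Z$ is quasi-finite over $\mathbb A_V^{d-1}$.

Put $W=Z\times_{\mathbb A_V^{d-1}}\operatorname{Spec}R$. By Zariski's main theorem, $W$ is open in a finite $R$-scheme $\overline W$. The diagonal $\Delta=Z\times_X\operatorname{Spec}R$ is a Cartier divisor in $W$, since it is a localization of a section of a smooth curve over $Z$. It is finite over $R$, hence closed in $\overline W$. As $\overline W$ is semilocal, the ideal of $\Delta$ has a generator $\delta$, and we can choose $\delta=1$ on $\overline W\setminus W$.

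Let $\beta$ be the flat pull-back of $\alpha$ from $Z_K$ to $W_K$, viewed as a chain on $\overline W_K$. Its boundary is supported where $\delta=1$. Hence $\partial(\{\delta\}\beta)=-\{\delta\}\partial\beta=0$ away from $\Delta$. Along $\Delta$, the boundary of $\{\delta\}\beta$ is $\alpha$ [Ro, Lemma 4.5]. Pushing forward to $\operatorname{Spec}R[1/\pi]$ shows that $\alpha$ is a boundary there. ∎

### 2.2. Extending a Nisnevich cover to a compactification

**Lemma 2.2.** *Let $X$ be an integral affine flat $V$-scheme of finite type, and let $x$ be a closed point of $X_k$. Let $X'\to X$ be étale of finite type. Assume that every point of $X\setminus\{x\}$ has a preimage with the same residue field.*

*Then $X=\overline X\setminus D$, with $\overline X$ integral and projective over $V$ and $D$ an ample effective Cartier divisor, such that for every $y\in\overline X\setminus\{x\}$ the map*
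$$\operatorname{Spec}\mathcal O^h_{\overline X,y}\times_{\overline X}X\to X$$
*lifts to $X'$.*

The rings $A$ in the proof are the semi-valuation rings of relative Riemann–Zariski spaces; compare [Te].

*Proof.* For $y\in X\setminus\{x\}$ the lift exists by Hensel's lemma, so only boundary points matter.

Let $X_0$ be a projective closure of $X$, with hyperplane at infinity $D_0$. Consider the cofiltered system of blow-ups $X_\lambda\to X_0$ with centre supported in $D_0$. It is stable under further blow-ups in the boundary. Let $D_\lambda$ be the pull-back of $D_0$ and $E_\lambda$ the exceptional divisor. For large $N$, the divisor $ND_\lambda-E_\lambda$ is ample and effective, with support $X_\lambda\setminus X$.

Let $(y_\lambda)\in\varprojlim D_\lambda$. Put $A=\varinjlim\mathcal O_{X_\lambda,y_\lambda}$, and let $g\in A$ be a local equation of $D_0$. We claim that $A^h[1/g]$ is a henselian local ring.

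Every finitely generated ideal of $A$ containing a power of $g$ is principal, because it can be blown up at some stage. Put $J=\bigcap_Ng^NA$, so that $J=gJ$. Considering the ideals $(a,g^N)$ in the local ring $A$, we see that every $a\in A\setminus J$ divides a power of $g$. It follows that $A[1/g]$ is local with maximal ideal $J$, and that $A/J$ is a valuation ring with fraction field $(A/J)[1/g]$.

Now $JA^h$ is an ideal of both $A^h$ and $A^h[1/g]$. The quotient $A^h[1/g]/JA^h=(A/J)^h[1/g]$ is a domain that is ind-étale over a field, so it is a field. The pair $(A^h,JA^h)$ is henselian, and this property depends only on the non-unital ring $JA^h$ [Ga1]. This proves the claim.

The closed point of $\operatorname{Spec}A^h[1/g]$ maps to a point of $X$ that specializes into $D_0$. That point is not $x$, because $x$ is closed in $X_0$. So $\operatorname{Spec}A^h[1/g]\to X$ lifts to $X'$. By finite presentation, there are an index $\lambda$ and an étale neighbourhood $W\to X_\lambda$ of $y_\lambda$, with trivial residue extension, such that $W\times_{X_\lambda}X\to X$ lifts to $X'$.

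The map $W\to X_\lambda$ has a section over a dense open subset $\Gamma$ of $\overline{\{y_\lambda\}}$. The required lift therefore exists at all points of $\Gamma$, and at all points above $\Gamma$ at later stages. The space $\varprojlim D_\lambda$ is compact in the constructible topology and surjects onto each $D_\lambda$. So finitely many of the sets $\Gamma$ cover it, and we take for $\overline X$ a stage dominating the corresponding $X_\lambda$. ∎

### 2.3. Proof of Theorem C

We push a class forward along a finite map to the generic fibre of $B_{m,d}$, where it must vanish. We choose the map so that, over the henselization of the base point, one sheet contributes the given class and the other sheets contribute zero.

**Step 1: reductions.** We use induction on $\dim R$, for all $V$ and $M$ at once. If $x\in X_K$, the statement is Rost's theorem. So let $x\in X_k$, let $X$ be étale over $B=B_{m,d}$, and let $b$ be the image of $x$. Absorbing units into one of the coordinates and lowering $m$, we may assume that $t_0,\dots,t_m$ all vanish at $x$.

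Some of $t_{m+1},\dots,t_d$ form a transcendence basis of $k(x)/k$. Adjoining them to $V$ and localizing at $(\pi)$, we may assume that $x$ is closed. Next we extend scalars to a local finite étale $V$-algebra whose residue field is the separable closure of $k$ in $k(x)$, and replace $x$ by the evident point above it. Neither operation changes $R$. Now $k(x)/k(b)$ is both separable and purely inseparable, so $k(x)=k(b)$. If $d=0$, then $R[1/\pi]$ is a field, so we assume $d\ge1$.

Take a class in $A^c(R[1/\pi],M)$ with $c>0$. Passing to an étale neighbourhood with the same residue field, we may assume that $X$ is affine and integral and that the class comes from $\alpha\in A^c(X_K,M)$.

Let $\xi\ne x$ be a generization of $x$. By induction, $\alpha$ vanishes on the generic fibre of an étale neighbourhood of $\xi$ with trivial residue extension. This neighbourhood has a section over a dense open subset of $\overline{\{\xi\}}$. By noetherian induction, finitely many such subsets contain all generizations $\xi\neq x$. Their union with $\{x\}$ is constructible, so it contains an open neighbourhood of $x$.

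After shrinking $X$, we thus obtain $X'\to X$ as in Lemma 2.2 with
$$\alpha|_{X'_K}=0.$$
Choose $\overline X$ and $D$ as in that lemma, and let $s$ be the canonical section of $\mathcal O(D)$.

**Step 2: the map.** For a nonempty subset $I\subset\{0,\dots,m\}$, let $Y_I\subset X$ be defined by $t_i=0$ for $i\in I$. It is smooth over $k$ of dimension $d+1-|I|$. Let $\overline Y_I$ be its closure in $\overline X$. For $I\subset\{1,\dots,m\}$, define
$$F_\varnothing=\overline X_k,\qquad F_I=(\overline Y_I\cap D)\cup\overline Y_{I\cup\{0\}}\quad(I\ne\varnothing).$$
Then $\dim F_I\le d-|I|$.

Choose $N\ge1$ such that the following hold locally on $\overline X$, where $g$ is a local equation of $D$.

* (a) For $1\le i\le m$, the function $g^{N-1}/t_i$ is regular on $\overline X_K$.
* (b) For each nonempty $I$, the ideal $\mathcal I_I$ of $\overline Y_I$ satisfies $g^N\mathcal I_I\subset\sum_{i\in I}t_i\mathcal O_{\overline X}$.

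This is possible because $t_i$ is a unit on $X_K$, and because the $t_i$ with $i\in I$ generate $\mathcal I_I$ on $X$.

For $i>m$, choose a monic polynomial $P_i\in V[T]$ such that $P_i(t_i)$ vanishes at $b$. For $1\le i\le m$, put $P_i=T$.

We choose successively, for $i=1,\dots,d$, integers $N_i\ge N$ and sections $s_i\in\Gamma(\overline X,\mathcal O(N_iD))$. Write $v_i=s_i/s^{N_i}\in\mathcal O(X)$, and let $H_i\subset\overline X$ be the zero set of the section $s^{N_i\deg P_i}P_i(v_i)$. Note that $H_i\cap D=\{s_i=0\}\cap D$. We require:

* $v_i\equiv1\pmod{\mathfrak m_x^2}$ if $i\le m$, and $v_i\equiv t_i\pmod{\mathfrak m_x^2}$ if $i>m$;
* $H_i$ contains no irreducible component of $D_K\cap H_1\cap\dots\cap H_{i-1}$;
* $H_i$ contains no positive-dimensional irreducible component of any $F_I\cap\bigcap_{l<i,\ l\notin I}H_l$.

Since $D$ is ample, the closure of each of these finitely many components contains a closed point of $D$. It suffices to make $s_i$ nonzero at these points, which differ from $x$. So all three conditions can be met for large $N_i$, by Serre vanishing.

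Counting dimensions, we find that $D_K\cap H_1\cap\dots\cap H_d=\varnothing$ and that the set
$$\Sigma=\bigcup_{I\subset\{1,\dots,m\}}\Bigl(F_I\cap\bigcap_{l\in\{1,\dots,d\}\setminus I}H_l\Bigr)$$
is finite. Define
$$\phi_0=\frac{t_0}{v_1\cdots v_m},\qquad\phi_i=t_iv_i\quad(1\le i\le m),\qquad\phi_i=v_i\quad(i>m).$$
Then $\phi_0\cdots\phi_m=\pi$, so these functions define a rational map $\phi\colon X\dashrightarrow B$.

At each point of $D_K$ some $s_i$ is nonzero. By (a), the function $1/\phi_i$ is then regular and zero at that point. By the valuative criterion, $(\phi_1,\dots,\phi_d)\colon X_K\to\mathbb A^d_K$ is proper, hence finite.

Let $\widetilde X\to B$ be the normalization of $B$ in $K(X)$ via $\phi$. It is finite. Its generic fibre $\widetilde X_K$ is the open subset of $X_K$ lying over $B_K\subset\mathbb A^d_K$.

Near $x$, the map $\phi$ is a morphism, and it agrees with the given étale map modulo $\mathfrak m_x^2$. The rings $\mathcal O_{B,b}$ and $\mathcal O_{X,x}$ are regular of the same dimension, so $\phi$ induces an isomorphism of their completions. Thus $\phi$ is étale at $x$ and induces an isomorphism of henselizations. By Zariski's main theorem, $\mathcal O_{X,x}=\mathcal O_{\widetilde X,z_0}$ for a point $z_0$ above $b$.

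**Step 3: for every $z\in\widetilde X$ above $b$, the ring $\mathcal O_{\widetilde X,z}$ dominates a local ring of $\overline X$.**

Let $w$ be a valuation of $K(X)$ whose ring dominates $\mathcal O_{\widetilde X,z}$. Then $w(\phi_i)>0$ for $0\le i\le m$, and $w(P_i(\phi_i))>0$ for $i>m$. Let $y\in\overline X_k$ be the centre of $w$. We show that $y\in\Sigma$.

Put $I=\{i\in\{1,\dots,m\}:s_i(y)\ne0\}$. Then $y\in H_l$ for every $l\notin I$, so it suffices to show that $y\in F_I$. This is clear if $I$ is empty. For $i\in I$ we have
$$w(t_i)=w(\phi_i)+N_iw(g)>Nw(g).$$
By (b), $w$ is positive on $\mathcal I_{I,y}$, so $y\in\overline Y_I$. If $y\in D$, then $y\in F_I$. If $y\in X$, the $v_i$ are regular at $y$, and $t_0=\phi_0v_1\cdots v_m$ gives $w(t_0)>0$. Then $y\in Y_{I\cup\{0\}}\subset F_I$.

The finite set $\Sigma$ lies in an affine open subset $\operatorname{Spec}A$ of $\overline X$. Hence every valuation ring of $K(X)$ dominating $\mathcal O_{\widetilde X,z}$ contains $A$. A normal local domain is the intersection of the valuation rings that dominate it. So $A\subset\mathcal O_{\widetilde X,z}$, which proves the claim.

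**Step 4: the trace.** For $z$ above $b$, put $T_z=\operatorname{Spec}\mathcal O^h_{\widetilde X,z}[1/\pi]$. Let $y\in\overline X$ be the point whose local ring is dominated by $\mathcal O_{\widetilde X,z}$.

If $y=x$, then $z=z_0$, because $\widetilde X$ is separated. If $y\ne x$, then $T_z\to X$ factors through $\operatorname{Spec}\mathcal O^h_{\overline X,y}\times_{\overline X}X$, and hence through $X'_K$. Therefore
$$\alpha|_{T_z}=0\qquad\text{for }z\ne z_0.$$

The scheme $B_K$ is the product of a split torus and an affine space. So $A^c(B_K,M)=0$, and $\phi_*(\alpha|_{\widetilde X_K})=0$. Base change to $\mathcal O^h_{B,b}[1/\pi]$ gives
$$0=\sum_z\phi_*(\alpha|_{T_z})=\phi_*(\alpha|_{T_{z_0}}).$$
Finally, $T_{z_0}=\operatorname{Spec}R[1/\pi]$ maps isomorphically onto $\operatorname{Spec}\mathcal O^h_{B,b}[1/\pi]$. Thus $\alpha$ vanishes on $R[1/\pi]$. ∎

## 3. The sheaves of vanishing cycles

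### 3.1. Cohen–Macaulay sheaves

Let $Z$ be an equidimensional $k$-scheme of finite type, and let $F$ be an étale sheaf of $\mathbb Z/p^r$-modules on $Z$. Let $\mathcal H^bF$ be the Nisnevich sheaf associated with $H^b_{\text{ét}}(-,F)$. Cohomology of $\mathcal H^bF$ always means Nisnevich cohomology.

The stalk of $\mathcal H^bF$ at $y$ is $H^b(k(y),F)$. So $\mathcal H^bF=0$ for $b\ne0,1$. For a locally closed subset $O$, write $F_O$ for the extension by zero of $F|_O$. The description of the stalks also gives $\mathcal H^b(F_O)=(\mathcal H^bF)_O$.

We call $F$ *Cohen–Macaulay (CM) on $Z$* if
$$H^a_y(\mathcal H^bF)=0\qquad\text{for all }b\text{ and all }a\ne\operatorname{codim}y,$$
for every point $y$ of every étale $Z$-scheme. The vanishing for $a>\operatorname{codim}y$ is automatic, by the bound on Nisnevich cohomological dimension.

**Lemma 3.1.** *The sheaf $F$ is CM if and only if it satisfies Gersten on all henselian local rings of étale $Z$-schemes. In that case, for $y$ of codimension $c$,*
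$$H_y^{c+b}(F)=H^c_y(\mathcal H^bF),$$
*and this group vanishes unless $b\in\{0,1\}$.*

*Proof.* The complexes $\operatorname{Cous}^b(-,F)$ form a complex of Nisnevich sheaves. Its term of degree $c$ is a sum of direct images from points of codimension $c$. Each such direct image has local cohomology only over its own point, and only in degree zero. So if these complexes resolve the sheaves $\mathcal H^bF$, then $F$ is CM.

Conversely, if $F$ is CM, the Leray spectral sequence gives the displayed formula. It identifies $\operatorname{Cous}^b(-,F)$ with the only nonzero row of the coniveau spectral sequence of $\mathcal H^bF$. This row therefore computes the Nisnevich cohomology of $\mathcal H^bF$. Now pass to a henselian local ring. ∎

### 3.2. A formula for conics

Let $\Lambda$ be a Tate twist of $\mathbb Z/p^r$ over $K$. For any $V$-scheme $X$ of finite type, put
$$\Psi^q_X(\Lambda)=\iota^*R^qj_*\Lambda.$$
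These sheaves are compatible with étale pull-back. We abbreviate $\Psi_X=\Psi_X^q(\Lambda)$ and $\Psi'_X=\Psi_X^{q-1}(\Lambda(-1))$. The Kummer map gives a pairing $\iota^*\mathbb G_m\otimes\Psi'_X\to\Psi_X$.

Let $f\colon C\to X$ be either $\mathbb P^1_X$, or the conic
$$\{T_0T_1=\tau T_2^2\}\subset\mathbb P^2_X,$$
where $\tau\in\mathcal O(X)$ is invertible on $X_K$. Let $\infty$ be the section at infinity, which is $(1:0:0)$ in the second case. It is a Cartier divisor. Its class $h\in\operatorname{Pic}C$ is trivial on $\infty$ and on $C\setminus\infty$. In both cases $C_K\cong\mathbb P^1_{X_K}$.

We will use twice the following remark.

$(*)$ Suppose that $0\to A'\to P\oplus P'\to A''\to0$ is exact, that $P'\subset A'$, and that $P\to A''$ is injective. Then $P'=A'$ and $P\cong A''$.

**Lemma 3.2.** *Let $O\subset X_k$ be locally closed, and put $F=(\Psi_C)_{f^{-1}O}$.*

1. *The map $(f^*,\,h\cup f^*)\colon(\Psi_X)_O\oplus(\Psi'_X)_O[-1]\to Rf_*F$ is an isomorphism.*
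2. *Let $Z'\subset X_k$ be closed, and let $Z\subset f^{-1}Z'$ be closed and disjoint from $\infty$. Then the map $H^*_Z(C_k,F)\to H^*_{f^{-1}Z'\setminus\infty}(C_k\setminus\infty,F)$ is zero.*

*Proof.* (1) By proper base change we may take $O=X_k$. Proper base change and the projective bundle formula on the generic fibre give
$$Rf_*\iota^*Rj_*\Lambda=\iota^*Rj_*\Lambda\oplus\iota^*Rj_*\Lambda(-1)[-2].$$
On the special fibre, $R^af_*$ vanishes on $p$-primary torsion sheaves for $a\ge2$. So for every $q$ we have an exact sequence
$$0\to R^1f_*\Psi_C^{q-1}(\Lambda)\to\Psi_X^q(\Lambda)\oplus\Psi_X^{q-2}(\Lambda(-1))\to f_*\Psi_C^q(\Lambda)\to0.$$
The second summand maps into the left term by $\pm h\cup f^*$. The first summand injects into the right term, because $f$ has a section. Apply $(*)$.

(2) By (1), the image in $H^*_{f^{-1}Z'}(C_k,F)$ of a class supported in $Z$ has the form $f^*u+h\cup f^*u'$. Pulling back along $\infty$ gives $u=0$. The second term vanishes on $C_k\setminus\infty$. ∎

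### 3.3. Smooth schemes and strata

The next proof is Gabber's method [Ga2], applied with an auxiliary factor $W$.

**Lemma 3.3.** *Let $W$ be a $V$-scheme of finite type, let $w\in W(k)$, and let $X$ be smooth over $V$. Let $E_X$ be the restriction of $\Psi_{W\times X}$ to $w\times X_k=X_k$. Then $E_X$ satisfies Gersten on every local ring of $X_k$, and it is CM.*

*Proof.* Let $y\in X_k$, and let $Z\ni y$ be closed of codimension at least $c+1$ in a neighbourhood of $y$. By [CHK, Proposition 2.1.2], it suffices to find a smaller neighbourhood $\Omega$ and a closed subset $Z''\supset Z\cap\Omega$ of $\Omega$, of codimension at least $c$, such that $H^*_{Z\cap\Omega}(\Omega,E_X)\to H^*_{Z''}(\Omega,E_X)$ is zero.

We apply Gabber's presentation lemma ([CHK, Theorem 3.1.1], and [HK] for finite $k$). It gives a neighbourhood $\Omega$, an open subset $\Omega'\subset\mathbb A_k^{d-1}$ and an étale map
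$$\varphi=(\psi,v)\colon\Omega\to\Omega'\times\mathbb A^1$$
with the following properties. The scheme $Z\cap\Omega$ is finite over $\Omega'$, it maps isomorphically onto a closed subscheme $Z_1$, and $\varphi^{-1}Z_1=Z\cap\Omega$.

After shrinking around the finite set $Z\cap\psi^{-1}\psi(y)$, the coordinates of $\varphi$ lift to an open subscheme of $X$. The lifted map to $\mathbb A^d_V$ is étale along $\Omega$, so $E_X|_\Omega=\varphi^*E_{\mathbb A^d}$. By excision, every class supported in $Z\cap\Omega$ comes from a class on $\Omega'\times\mathbb P^1$ supported in $Z_1$. By Lemma 3.2(2), it vanishes once the support is enlarged to $Z''=\psi^{-1}\psi(Z\cap\Omega)$.

This proves the first assertion. Étale $X_k$-schemes lift locally to étale $X$-schemes, so the second follows by taking colimits and applying Lemma 3.1. ∎

Now let $X$ be strictly semistable. A *stratum* is a connected component of the locus in $X_k$ where exactly a given number of irreducible components meet. The closure of a stratum is smooth over $k$.

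**Lemma 3.4.** *For every stratum $O$, the sheaf $(\Psi_X)_O$ is CM on $\overline O$.*

*Proof.* We may take $X=B_{m,d}$. Then $O$ is given by $t_i=0$ for $i\in I$ and $t_l\ne0$ for $l\in J_0=\{0,\dots,m\}\setminus I$, and we may assume $0\in I$. Put $J=\{0,\dots,d\}\setminus I$, so that $\overline O=\mathbb A^J_k$. Let
$$W=\operatorname{Spec}V[t_i:i\in I]/(\textstyle\prod_{i\in I}t_i-\pi),$$
and let $w$ be its origin.

Replacing $t_0$ by $t_0\prod_{l\in J_0}t_l$ identifies $X$ with $W\times\mathbb A^J$ over the locus where all $t_l$ with $l\in J_0$ are invertible. Hence $(\Psi_X)_O\cong E_O$, where $E=E_{\mathbb A^J}$ is the sheaf of Lemma 3.3. There is an exact sequence
$$0\to\mathcal H^b(E_O)\to\mathcal H^bE\to\bigoplus_{l\in J_0}\mathcal H^b(E_{\{t_l=0\}})\to\bigoplus_{l<l'\text{ in }J_0}\mathcal H^b(E_{\{t_l=t_{l'}=0\}})\to\cdots.$$

For $L\subset J_0$, the restriction of $E$ to $\{t_l=0:l\in L\}$ is again of the type considered in Lemma 3.3, with $W\times\mathbb A^L$ in place of $W$. So it is CM on this subspace, which has codimension $|L|$. At a point of codimension $c$ in $\overline O$, the term of degree $a$ of the resolution therefore has local cohomology only in degree $c-a$. Thus $\mathcal H^b(E_O)$ has local cohomology only in degree $c$. ∎

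### 3.4. The semistable case

**Proposition 3.5.** *If $X$ is strictly semistable, then $\Psi^q_X(\Lambda)$ is CM on $X_k$ for all $q$ and $\Lambda$.*

*Proof.* We treat schemes étale over $B_{m,d}$ by induction on $m$. The case $m=0$ is Lemma 3.3.

For $m\ge1$ we change notation. Let $X$ be any scheme étale over $B_{m-1,d-1}$, let $\tau$ be its coordinate $t_0$, and let $f\colon C\to X$ be the conic $T_0T_1=\tau T_2^2$. When $X=B_{m-1,d-1}$, the chart $T_2\ne0$ is $B_{m,d}$.

Over $\{\tau=0\}$, the nodes of the fibres form a section $\sigma$. Away from the nodes, $C$ is covered by two copies of $\mathbb A^1_X$, so $\Psi_C$ is CM there by induction. The sheaves $\Psi_X$ and $\Psi'_X$ are also CM by induction.

A point of an étale $C_k$-scheme lying above a node has the same henselization as a node $\sigma(s)$ for another choice of $X$. So, here and in Step 1, it suffices to check the CM condition at the points $\sigma(s)$, for all $X$. Cohomology with supports in a fibre $C_s$ is taken after localizing the base at $s$.

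**Step 1. For each stratum $O$ of $X_k$, the sheaf $F=(\Psi_C)_{f^{-1}O}$ is CM on $f^{-1}\overline O$.**

If $\tau\ne0$ on $O$, then $f^{-1}O$ is a stratum of $C_k$ with closure $f^{-1}\overline O$, and Lemma 3.4 applies.

Otherwise $f^{-1}\overline O$ is a union of two projective lines over $\overline O$, meeting along $\sigma(\overline O)$. The set $f^{-1}O$ consists of three strata, and we get an exact sequence
$$0\to F_0\oplus F_1\to F\to F_\sigma\to0,\qquad F_\sigma=F_{\sigma(O)},$$
which stays exact after applying $\mathcal H^b$. By Lemma 3.4, $F_0$ and $F_1$ are CM on the two lines, and $F_\sigma$ is CM on $\sigma(\overline O)$.

Let $s\in\overline O$ have codimension $e$, and put $x=\sigma(s)$. Then $H^a_x(\mathcal H^bF)=0$ for $a\ne e,e+1$. So the Leray spectral sequence degenerates, and we have maps
$$H_x^{e+b}(F)\twoheadrightarrow H^e_x(\mathcal H^bF)\hookrightarrow H^e_x(\mathcal H^bF_\sigma)=H_x^{e+b}(F_\sigma).$$
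The composite factors through $H^{e+b}_{C_s\setminus\infty}(C_k\setminus\infty,F)$, so it is zero by Lemma 3.2(2). Hence $H^e_x(\mathcal H^bF)=0$, as required.

**Step 2. In the Nisnevich topology, the map**
$$(f^*,\,h\cup f^*)\colon\mathcal H^b\Psi_X\oplus(\mathcal H^b\Psi'_X)[-1]\to Rf_*\mathcal H^b\Psi_C\tag{2}$$
**is an isomorphism.**

The map is defined because $h$ is a Zariski cohomology class. Filtering by the strata $O$ of $X_k$, we may replace $\Psi_X$, $\Psi'_X$ and $\Psi_C$ by $G=(\Psi_X)_O$, $G'=(\Psi'_X)_O$ and the sheaf $F$ of Step 1.

A bounded Nisnevich complex is zero if all its local cohomology groups vanish. Indeed, otherwise we could choose a point of least codimension with nonzero stalk, and there the stalk equals the local cohomology. So it suffices to check (2) on local cohomology at each point $s\in\overline O$, for all $X$.

Let $s$ have codimension $e$ in $\overline O$. The points of $C_s$ have codimension $e$ or $e+1$ in $f^{-1}\overline O$. By Step 1, $H^a_{C_s}(\mathcal H^bF)=0$ for $a\ne e,e+1$. This gives exact sequences
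$$0\to H_{C_s}^{e+1}(\mathcal H^{b-1}F)\to H_{C_s}^{e+b}(F)\to H^e_{C_s}(\mathcal H^bF)\to0.$$
By Lemmas 3.2(1), 3.4 and 3.1, the middle term is
$$H^e_s(\mathcal H^bG)\oplus H^e_s(\mathcal H^{b-1}G').$$
The second summand maps into the left term by $\pm h\cup f^*$. The first injects into the right term, because of the section $\infty$. Applying $(*)$ for all $b$ proves Step 2.

**Step 3. Conclusion.** Let $s$ have codimension $e$ in $X_k$, with $\tau(s)=0$. The node $x=\sigma(s)$ has codimension $e+1$ in $C_k$. Let $a\le e$.

Since $\Psi_C$ is CM away from the nodes, the cohomology of $\mathcal H^b\Psi_C$ with supports in $C_s\setminus\{x\}$ vanishes in degree $a-1$. Together with (2), this gives an injection
$$H^a_x(\mathcal H^b\Psi_C)\hookrightarrow H^a_{C_s}(\mathcal H^b\Psi_C)=H^a_s(\mathcal H^b\Psi_X)\oplus H_s^{a-1}(\mathcal H^b\Psi'_X).$$
The second summand is zero because $\Psi'_X$ is CM. Pull-back along $\infty$ is injective on the first summand, and it kills every class supported at $x$. Hence $H^a_x(\mathcal H^b\Psi_C)=0$. ∎

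## 4. Proofs of Theorem A and Corollary D

For $x\in X_K$, Theorems A and B and Corollary D are the theorems of Bloch–Ogus and Quillen; see [CHK]. From now on $x\in X_k$, and $R$ is as in Theorem A or Theorem B. Put
$$U=\operatorname{Spec}R[1/\pi],\qquad S=\operatorname{Spec}R/\pi,\qquad\Lambda=\mu_{p^r}^{\otimes n}.$$
Write $\pi=t_0\cdots t_m$, where $t_0,\dots,t_m$ are the coordinates of a chart and all vanish at $x$.

We need the following known fact.

**(Sym)** Let $A$ be a local ring of a smooth scheme over a field of characteristic $p$, or a semilocal ring of such a scheme if the field is infinite. Then $A^0(A,K^M_*/p^r)$ is generated by symbols of units of $A$.

The integral version is [Ke, Proposition 10 and Theorem 13] in the local case and [EM] in the semilocal case. It implies the version modulo $p^r$, because $A^1(A,K^M_*)=0$ and the Milnor $K$-groups of fields of characteristic $p$ have no $p$-torsion [Iz].

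**Lemma 4.1.** *We have $A^c(S,K^M_*/p^r)=0$ for $c>0$. Every element of $A^0(S,K^M_*/p^r)$ is the residue of a sum of symbols with entries in $R[1/\pi]^\times$.*

*Proof.* Put $S_i=\operatorname{Spec}(R/t_i)[1/t_{i+1}\cdots t_m]$. The group $A^c(S_i,K^M_*/p^r)$ vanishes for $c>0$, and for $c=0$ it is generated by symbols of units. To see this, start from Rost's theorem and (Sym) for the quotients of $R/t_i$ by subsets of the $t_l$. Then invert the $t_l$ one at a time, using the localization sequence.

The scheme $S_i$ is open in $\{t_i\cdots t_m=0\}$, with complement $\{t_{i+1}\cdots t_m=0\}$. Localization now gives the first assertion.

For the second, take a cycle of codimension zero supported on $\{t_i\cdots t_m=0\}$. Its restriction to $S_i$ lifts to a sum $\xi$ of symbols of units of $R[1/t_{i+1}\cdots t_m]$. Subtracting the residue of $\{t_i\}\xi$ leaves a cycle supported on $\{t_{i+1}\cdots t_m=0\}$. Repeat this for $i=0,\dots,m$. ∎

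Put $Q=R\iota^!\mathfrak T[1]$, so that there is a triangle
$$\iota^*\mathfrak T\to\iota^*Rj_*\Lambda\to Q.\tag{3}$$
By (1), the étale cohomology sheaves $Q^q$ of $Q$ are $0$ for $q<n$, $\nu$ for $q=n$, and $\Psi^q(\Lambda)$ for $q>n$.

**Lemma 4.2.** *The complex $Q$ satisfies Gersten on $S$.*

*Proof.* We first check that each sheaf $Q^q$ satisfies Gersten on $S$, and that its Cousin complexes vanish outside rows $0$ and $1$.

For $q>n$, this follows from Lemma 3.1 together with Proposition 3.5 (for Theorem A) or Lemma 3.3 (for Theorem B).

For $\nu$ the statement is known; see [S3, Introduction]. We recall the reason. Sato's purity theorem [Sa1, Theorem 2.4.2] shows that the negative rows vanish and that row $0$ is the cycle complex beginning with $K^M_{n-1}/p^r$. This row has no higher cohomology, by Lemma 4.1. The rows $b\ge2$ vanish, because the punctured spectrum of a $c$-dimensional local ring is covered by $c$ affine open sets. Since $H^a(S,\nu)=0$ for $a\ge2$, the coniveau spectral sequence forces row $1$ to resolve $H^1(S,\nu)$.

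The hypercohomology spectral sequences now give compatible exact sequences
$$0\to\operatorname{Cous}^1(S,Q^{q-1})\to\operatorname{Cous}^q(S,Q)\to\operatorname{Cous}^0(S,Q^q)\to0,$$
$$0\to H^1(S,Q^{q-1})\to H^q(S,Q)\to H^0(S,Q^q)\to0.$$
The lemma follows. ∎

Let $\partial^q\colon H^q(U,\Lambda)\to H^q(S,Q)$ be the boundary map of the localization sequence.

**Proposition 4.3.** *The complex $(G_q)$ has cohomology $\operatorname{coker}\partial^{q-1}$ at its first term and $\operatorname{coker}\partial^q$ at its height one term, and it is exact elsewhere. For $q\le n$, the map $\partial^q$ is surjective. For $q\ge n+1$, its cokernel is a quotient of the cokernel of*
$$\rho^q\colon H^q(U,\Lambda)\to H^q(S,\iota^*Rj_*\Lambda).$$

*Proof.* By purity in characteristic zero, $\operatorname{Cous}^q(U,\Lambda)$ is a graded piece of the cycle complex of the cycle module $\bigoplus_aH^a(-,\Lambda(a-q))$. By Theorem C or Lemma 2.1, it has no higher cohomology. So the coniveau spectral sequence of $U$ degenerates, and $\Lambda$ satisfies Gersten on $U$.

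Separating the points of $S$ from those of $U$ gives an exact sequence of complexes
$$0\to\operatorname{Cous}^q(S,Q)[-1]\to\operatorname{Cous}^q(R,\mathfrak T)\to\operatorname{Cous}^q(U,\Lambda)\to0.$$
By Lemma 4.2, the middle complex has cohomology $\ker\partial^q$ in degree $0$, cohomology $\operatorname{coker}\partial^q$ in degree $1$, and no other cohomology. Comparing with the localization sequence
$$H^{q-1}(U,\Lambda)\xrightarrow{\partial^{q-1}}H^{q-1}(S,Q)\to H^q(R,\mathfrak T)\to H^q(U,\Lambda)\xrightarrow{\partial^q}H^q(S,Q)$$
proves the first assertion.

For $q<n$, the target of $\partial^q$ is zero. For $q=n$, it is $H^0(S,\nu)=A^0(S,K^M_{n-1}/p^r)$, and $\partial^n$ is surjective by Lemma 4.1. For $q\ge n+1$, we have $H^{q+1}(S,\iota^*\mathfrak T)=0$, because $\mathfrak T$ lies in degrees at most $n$ and $\operatorname{cd}_pS\le1$. By (3), the map $H^q(S,\iota^*Rj_*\Lambda)\to H^q(S,Q)$ is then surjective. ∎

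*Proof of Theorem A.* Since $R$ is henselian local, every $\rho^q$ is an isomorphism. Apply Proposition 4.3. ∎

*Proof of Corollary D.* The groups $K_*(-;\mathbb Z/p^r)$ of fields form a cycle module over $K$. In characteristic $p$ they equal $K^M_*/p^r$ [GeL]. So the unaugmented Gersten complex of $R$ is an extension of the cycle complex of $U$ by the shifted cycle complex of $S$ with coefficients in $K_*^M/p^r$.

By Theorem C and Lemma 4.1, these two cycle complexes have no higher cohomology, and the boundary map between their groups $A^0$ is surjective. Hence the unaugmented Gersten complex has no higher cohomology. The Brown–Gersten–Quillen spectral sequence degenerates and identifies its $H^0$ with $K_q(R;\mathbb Z/p^r)$. ∎

## 5. Proof of Theorem B

Now let $R=\mathcal O_{X,x}$ with $X$ smooth. Let $\widetilde R$ be the henselization of $R$ along the ideal $(p)$, and put $\widetilde U=\operatorname{Spec}\widetilde R[1/p]$. By Gabber's affine base change theorem [Ga3], $\rho^q$ is the restriction map
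$$H^q(U,\Lambda)\to H^q(\widetilde U,\Lambda).$$

For a finite extension $L/K$, let $V_L$ be the integral closure of $V$ in $L$. Put $R_L=R\otimes_VV_L$, and define $\widetilde R_L$, $U_L$ and $\widetilde U_L$ by the same base change. Cohomology with $\mathbb Z_p$-coefficients means continuous étale cohomology.

**Lemma 5.1.** *For $q,s\ge1$, the map $H^q(U_L,\mathbb Z_p(q))\to H^q(\widetilde U_L,\mu_{p^s}^{\otimes q})$ is surjective.*

*Proof.* By dévissage we may take $s=1$. By corestriction, it suffices to show that each class becomes a sum of symbols of units of $R_{L'}[1/p]$ over some finite extension $L'/L$ of degree prime to $p$.

So we may assume $\mu_p\subset L$. If $k$ is finite, we may also pass to the cyclotomic $\mathbb Z_\ell$-extension of $L$ for a prime $\ell\ne p$, since an identity of cohomology classes descends to a finite level. Then $V_L$ is a semilocal Dedekind ring with infinite residue fields, and $R_L$ is a semilocal ring of a smooth $V_L$-scheme.

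The map $R_L[1/p]^\times\to\widetilde R_L[1/p]^\times/p$ is surjective. Indeed, $R_L$ and $\widetilde R_L$ are regular semilocal rings with the same prime divisors above $p$, so it suffices to treat units of $\widetilde R_L$. Such a unit is congruent to a unit of $R_L$ modulo $p^3$, and $1+p^3\widetilde R_L$ consists of $p$-th powers.

It remains to show that $H^q(\widetilde U_L,\mu_p^{\otimes q})$ is generated by symbols of units on $\widetilde U_L$. The ring $\widetilde R_L$ is a product indexed by the maximal ideals of $V_L$, and we treat one factor. Let $\varpi$ be a uniformizer at that maximal ideal, let $U'$ be the generic fibre of the factor, and let $S'$ be its reduced special fibre. Put $N^a=\Psi^a(\mu_p^{\otimes a})$. Since $\mu_p\subset L$, affine base change gives an exact sequence
$$0\to H^1(S',N^{q-1})\to H^q(U',\mu_p^{\otimes q})\to H^0(S',N^q)\to0.$$

By Bloch and Kato [BK, Corollary 1.4.1], $N^a$ has a finite filtration of the following form.

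* The top quotient is $\Omega^a_{\log}\oplus\Omega^{a-1}_{\log}$. The symbols $\{y_1,\dots,y_a\}$ and $\{y_1,\dots,y_{a-1},\varpi\}$ of units $y_i$ map to the corresponding logarithmic forms.
* The other quotients are sums of sheaves $\Omega^b$ or $\Omega^b/\ker d$, with $b\in\{a-1,a-2\}$. The form $\bar u\,d\log\bar y_1\wedge\dots\wedge d\log\bar y_b$ is represented by a symbol $\{1+\varpi^eu,y_1,\dots,y_b\}$, with $\varpi$ appended if $b=a-2$.

The quotients of the second kind are quasi-coherent via Frobenius. So they have no $H^1$ on $S'$, and their sections come from global forms. The ring $\mathcal O(S')$ is additively generated by units, so these sections are represented by sums of symbols. The sections of the top quotient are represented by sums of symbols by (Sym) and the Bloch–Gabber–Kato theorem. Hence $H^0(S',N^q)$ is generated by symbols.

Likewise, $H^1(S',N^{q-1})$ injects into $H^1$ of the top quotient. The group $H^1(S',\Omega^b_{\log})$ is a quotient of $\Omega^b(S')$, and the class of $\bar u\,d\log\bar y_1\wedge\dots\wedge d\log\bar y_b$ is the cup product of the Artin–Schreier class of $\bar u$ with a logarithmic form. So the image of $H^1(S',N^{q-1})$ in $H^q(U',\mu_p^{\otimes q})$ is generated by products of classes in $H^1(U',\mu_p)$ with symbols. These products are symbols, because $\operatorname{Pic}U'=0$. ∎

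To change the twist we use coflasque resolutions, as in the treatment of the Grunwald–Wang theorem by Colliot-Thélène and Sansuc [CS2], following Saltman.

**Proposition 5.2.** *If $G=\operatorname{Gal}(L(\mu_{p^r})/L)$ is cyclic, then $H^q(U_L,\Lambda)\to H^q(\widetilde U_L,\Lambda)$ is surjective for all $q\ge1$.*

*Proof.* Consider the finite $G$-module $A=\Lambda(-q)$. Choose an exact sequence
$$0\to P'\to P\to A\to0$$
in which $P$ is a permutation lattice and $P^H\to A^H$ is surjective for every subgroup $H$. Then $H^1(H,P')=0$ for all $H$. Since $G$ is cyclic, the theorem of Endo and Miyata shows that $P'$ is a direct summand of a permutation lattice [CS1, Proposition 2].

By Lemma 5.1 and the Bockstein sequence, $H^{q+1}(\widetilde U_{L'},\mathbb Z_p(q))$ has no $p$-torsion for any finite extension $L'/L$. By Shapiro's lemma, the same holds for $H^{q+1}(\widetilde U_L,P'\otimes\mathbb Z_p(q))$. The connecting map from the torsion group $H^q(\widetilde U_L,\Lambda)$ to this group is therefore zero. Hence
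$$H^q(\widetilde U_L,P\otimes\mathbb Z_p(q))\to H^q(\widetilde U_L,\Lambda)$$
is surjective.

This map factors through $H^q(\widetilde U_L,P\otimes\mu_{p^r}^{\otimes q})$. By Lemma 5.1 and Shapiro's lemma, every class in that group comes from $U_L$. ∎

*Proof of Theorem B(1) and (2).* Part (1) follows from Proposition 4.3 and Proposition 5.2 with $L=K$. For (2), apply Proposition 5.2 with $L=K(\sqrt{-1})$. By corestriction, $\operatorname{coker}\rho^q$ is killed by $2$ for $q\ge1$. Proposition 4.3 now gives all the assertions. ∎

*Proof of Theorem B(3).* We adapt Wang's counterexample to Grunwald's theorem. Let $K=\mathbb Q(\sqrt3)$. It has a unique place $v$ above $2$, with $v(2)=2$ and valuation ring $V=\mathbb Z_{(2)}[\sqrt3]$. By localization and excision, the kernel of $H^2(V,\mathbb Z/8)\to H^2(K,\mathbb Z/8)$ is the cokernel of
$$H^1(K,\mathbb Z/8)\to H^1(K_v,\mathbb Z/8)/H^1_{\mathrm{nr}}(K_v,\mathbb Z/8).$$
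We view local classes as characters of $K_v^\times$. The factorization
$$T^8-16=(T^2-2)(T^2+2)(T^2-2T+2)(T^2+2T+2)$$
shows that $16$ is an eighth power in a field of characteristic zero exactly when one of $2,-2,-1$ is a square. This holds in every completion of $K$ other than $K_v$, and it fails in $K_v=\mathbb Q_2(\sqrt3)$.

By global reciprocity, the component at $v$ of every global class therefore vanishes on $16$. Unramified classes also vanish on $16$, because $v(16)=8$. Since $16\notin K_v^{\times8}$, some character $K_v^\times\to\mathbb Z/8$ is nonzero on $16$. So the cokernel is nonzero. ∎

## References

[BK] S. Bloch, K. Kato, *p-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).

[CHK] J.-L. Colliot-Thélène, R. Hoobler, B. Kahn, *The Bloch–Ogus–Gabber theorem*, Fields Inst. Commun. 16 (1997).

[CS1] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. ÉNS 10 (1977).

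[CS2] J.-L. Colliot-Thélène, J.-J. Sansuc, *Principal homogeneous spaces under flasque tori: applications*, J. Algebra 106 (1987).

[EM] P. Elbaz-Vincent, S. Müller-Stach, *Milnor K-theory of rings, higher Chow groups and applications*, Invent. Math. 148 (2002).

[Fe] N. Feld, *Finite-coefficient Gersten injectivity fails in ramified mixed characteristic*, arXiv:2608.05005.

[Ga1] O. Gabber, *K-theory of Henselian local rings and Henselian pairs*, Contemp. Math. 126 (1992).

[Ga2] O. Gabber, *Gersten's conjecture for some complexes of vanishing cycles*, Manuscripta Math. 85 (1994).

[Ga3] O. Gabber, *Affine analog of the proper base change theorem*, Israel J. Math. 87 (1994).

[Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).

[GeL] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).

[GiL] H. Gillet, M. Levine, *The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case*, J. Pure Appl. Algebra 46 (1987).

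[HK] A. Hogadi, G. Kulkarni, *Gabber's presentation lemma for finite fields*, J. reine angew. Math. 759 (2020).

[Iz] O. Izhboldin, *On p-torsion in $K^M_*$ for fields of characteristic p*, Adv. Soviet Math. 4 (1991).

[Ke] M. Kerz, *Milnor K-theory of local rings with finite residue fields*, J. Algebraic Geom. 19 (2010).

[L1] M. Lüders, *The Gersten conjecture for p-adic étale Tate twists and the p-adic cycle class map*, arXiv:2403.11853.

[L2] M. Lüders, *Bloch–Ogus theory for smooth and semi-stable schemes in mixed characteristic*, arXiv:2201.11553.

[OA] OpenAI, *An integral counterexample to Gersten's conjecture*, preprint (2026), github.com/openai/math.

[Ro] M. Rost, *Chow groups with coefficients*, Doc. Math. 1 (1996).

[S1] M. Sakagaito, *On a generalized Brauer group in mixed characteristic cases*, arXiv:1710.11449.

[S2] M. Sakagaito, *On a generalized Brauer group in mixed characteristic cases, II*, arXiv:2103.12288.

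[S3] M. Sakagaito, *Gersten-type conjecture for henselian local rings of normal crossing varieties*, arXiv:2402.18042.

[Sa1] K. Sato, *Logarithmic Hodge–Witt sheaves on normal crossing varieties*, Math. Z. 257 (2007).

[Sa2] K. Sato, *p-adic étale Tate twists and arithmetic duality*, Ann. Sci. ÉNS 40 (2007).

[Sa3] K. Sato, *Cycle classes for p-adic étale Tate twists and the image of p-adic regulators*, Doc. Math. 18 (2013).

[Te] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. 185 (2011).
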